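# Tightening curves and graphs on surfaces with quadratically many moves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every multicurve with $n$ crossings on a compact orientable surface can be put in minimal position by $O(n^2)$ homotopy moves, none of which increases the number of crossings. The constant is absolute and the exponent is optimal. For such monotone sequences, the best previous bounds were cubic on a fixed surface with boundary, quintic on a fixed closed surface of genus at least two, and exponential on the torus. The same proof reduces every $n$-edge surface graph, with any number of terminals, by $O(n^2)$ facial electrical transformations. It also connects any two homotopic closed curves with at most $n$ crossings by $O(n^2)$ moves, answering a question of Chang and Erickson.

## 1. Introduction

Throughout, $\Sigma$ is a compact connected orientable surface, of genus $g$ with $b$ boundary circles. A *multicurve* is a finite family of unoriented closed curves, its *components*, whose only multiple points are transverse double points, called *crossings*. It is *tight* if no homotopic multicurve has fewer crossings.

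We consider four local moves, each applied to a face that is a disc:

- $1\to0$ removes a monogon;
- $2\to0$ removes a bigon by pulling its sides apart;
- $2\to1$ contracts a bigon to a single crossing;
- $3\to3$ flips a triangle.

The moves $1\to0$, $2\to0$, $3\to3$ are the *monotone homotopy moves*. Together with their inverses they are the *homotopy moves*. The moves $1\to0$, $2\to1$, $3\to3$ are the *monotone electrical moves*. On medial graphs they correspond to the facial degree-1, series-parallel and ΔY transformations.

Ambient isotopy is free. As in [6], so is deleting a crossing-free circle that bounds an empty disc. (Otherwise any bound must also depend on the number of components [4].)

### Previous results

Chang and Erickson [3] proved $\Omega(n^{3/2})$ lower bounds for both kinds of moves in the plane. They asked how many moves are needed to connect two homotopic curves on a surface of higher genus.

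Matching planar upper bounds were later found by Chang and Erickson [4] and by Aranguri, Chang and Fridman [1]. Outside the plane the known lower bounds are $\Omega(n^2)$. They apply to connecting homotopic curves in positive genus [4], to tightening one curve in the annulus [5], and to facial electrical reduction of plane graphs with two terminals [2].

Monotone tightening is always possible, by Hass and Scott [11] and de Graaf and Schrijver [9]. A quadratic bound was known only in special cases, such as curves homotopic to simple curves [4, 10]. The best general bounds were as follows.

| Problem | Previous upper bound |
|---|---|
| One curve, arbitrary homotopy moves | $O(n^4)$, and roughly cubic for fixed $\Sigma$ [5] |
| Multicurve, monotone, $b>0$ | $O((g+b)n^3)$ [6] |
| Multicurve, monotone, $b=0$, $g\ge2$ | $O(n^5\log^3 g/g^2+gn^3)$ [6] |
| Multicurve, monotone, torus | exponential [9] |

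Chang and de Mesmay [6] deduced polynomial bounds for electrical reduction from their monotone bounds. Dubois [7] computes a tight representative in near-linear time, but does not bound the number of moves.

### New results

**Theorem A.** *There is an absolute constant $C$ such that every multicurve with $n$ crossings on a compact orientable surface can be turned into a tight multicurve by at most $Cn^2$ monotone homotopy moves. The same holds for monotone electrical moves.*

**Theorem B.** *Let $G$ be a graph with $n$ edges and any set of terminal vertices, cellularly embedded in a closed orientable surface. Consider facial electrical transformations that delete no terminal. Then $O(n^2)$ of them, none increasing the number of edges, reduce $G$ to the fewest edges attainable by any sequence of such transformations and their inverses.*

**Theorem C.** *Any two homotopic closed curves with at most $n$ crossings on a compact orientable surface are connected by $O(n^2)$ homotopy moves, through curves with at most $n$ crossings.*

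All constants are independent of the surface and of the number of terminals. By the lower bounds above, all three bounds are optimal up to a constant factor. We do not treat non-orientable surfaces or non-facial transformations.

### Method

We group parallel strands into bands along an immersed train track [12], and repeatedly split a widest band. This is related to the pipe expansions of [6]. The main new point is the accounting. Each crossing has a *load*, essentially the width of its band. Loads start at $O(n)$ and never increase, and each triangle flip is paid for by a unit of load.

For closed surfaces we follow [6] in looking for punctures that do not affect tightening. We obtain them as the singularities of a line field transverse to the multicurve. The torus needs a separate argument.

We prove both parts of Theorem A together. In Sections 2–5, "move" means a monotone move of one fixed kind, homotopy or electrical. Thus $n$ bounds the number of crossings at all times.

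## 2. Tools

### 2.1 Tangles

A *tangle* is a generic family of proper arcs (*strands*) and closed curves in a disc. It is *reduced* if it has no closed curves, its strands are simple, and any two strands cross at most once.

A *wiring diagram* is a tangle in a rectangle whose strands (*wires*) run monotonically from left to right. We write it as a word in letters $s_i$, where $s_i$ crosses the $i$th and $(i+1)$st wires from the bottom. Commuting $s_i$ and $s_j$ with $|i-j|\ge2$ is an isotopy.

The first lemma goes back to Steinitz [13].

**Lemma 1.**

(a) *Suppose the boundary of a disc is divided into two arcs $\lambda,\lambda'$, and every strand of a reduced tangle joins $\lambda$ to $\lambda'$. If there is a crossing, then some triangular face has one side on $\lambda$ and two sides on strands. Consequently the tangle is isotopic to a wiring diagram.*

(b) *In a non-reduced tangle with at most $n$ crossings, either a circle can be deleted, or at most $n$ moves inside the disc decrease the number of crossings.*

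*Proof.* (a) The two strand segments from a crossing $x$ to $\lambda$ bound a triangle $\Delta_x$ based on $\lambda$. Among crossings that come first, starting from $\lambda$, on at least one strand, choose $x$ with $\Delta_x$ minimal. One strand side of $\Delta_x$ is uncrossed. If the other is crossed, let $y$ be its first crossing. The strand entering $\Delta_x$ at $y$ must end on the base, so $\Delta_y\subsetneq\Delta_x$, a contradiction. Thus $\Delta_x$ is a face. Peeling off such triangles one at a time gives the wiring diagram.

(b) The tangle contains a simple closed curve with at most two corners. Choose one bounding a minimal disc $B$. By minimality, no closed component lies in the interior of $B$, and every maximal subpath through the interior is simple. Such a subpath cuts $B$ into two discs, each of which must have at least three corners.

So either $B$ is a face and we are done, or $B$ has two corners and all these subpaths join interior points of its two sides. In the latter case they cross pairwise at most once, again by minimality. Using (a), push one side of $B$ over the interior crossings one at a time. Then push each subpath over a corner, and apply a move to the empty bigon. This takes at most $n$ moves. ∎

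Call a family of curves on a surface *locally reduced* if every embedded disc with generic boundary cuts out a reduced tangle. By Lemma 1(b), **at most $n^2$ moves make any multicurve locally reduced.** On the sphere and the disc, only the empty multicurve is locally reduced, so Theorem A holds there.

The next lemma is a quantitative form of Ringel's theorem, proved by the usual induction (compare [6, 11]).

**Lemma 2.** *Suppose two reduced tangles join the same pairs of boundary points, and have at most $n$ crossings and $T$ triples of pairwise crossing strands. Then they are connected by at most $2T\le n^{3/2}$ moves $3\to3$.*

*Proof.* Choose a strand $c$ cutting off a boundary interval $I$ that contains both ends of no other strand. In each tangle, use Lemma 1(a) to push $c$ over all crossings between $c$ and $I$. Each move corresponds to a different pairwise crossing triple containing $c$. The tangles now agree in a collar of $I$ containing $c$. Remove this collar and induct. Finally, a graph with $n$ edges has at most $(2n)^{3/2}/6$ triangles. ∎

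A *shuffle* is a reduced wiring diagram with wires coloured 0 and 1, in which equally coloured wires never cross, and colour 0 lies below colour 1 at the right end. No three wires cross pairwise. By Lemma 2, a shuffle is therefore determined up to isotopy by the sequence of colours at its left end.

Suppose a disc has three boundary intervals $E_1,E_2,E_3$ with disjoint interiors, and each strand of a reduced tangle joins two different intervals. Its *standard form* is the following tangle with the same endpoint pairs. Next to each $E_i$, a shuffle sorts the strands by destination. The three resulting groups run in three disjoint bands, each containing a reduced wiring diagram for the required permutation. The standard form is reduced, so Lemma 2 reaches it.

### 2.2 Seams

A *seam system* on a surface $S$ with boundary is a set of disjoint simple proper arcs, the *seams*, cutting $S$ into discs, the *cells*. Let $\gamma$ be a generic family of closed curves and proper arcs. The system is *efficient* for $\gamma$ if no strand of $\gamma$ in a cell has both ends on the same seam side.

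In the universal cover the cells form a tree. For an efficient system, lifts of components of $\gamma$ do not backtrack in this tree, so they cross each lifted seam at most once.

**Lemma 3.** *If $\gamma$ is locally reduced, any seam system can be made efficient by an isotopy of the seams that fixes $\partial S$ and increases no seam's number of crossings with $\gamma$.*

*Proof.* The tangle in each cell is reduced. Suppose a strand $c$ cuts off an interval $I$ of a seam side. Every strand crossing $c$ does so once, and hence has an end in the interior of $I$. Rerouting the seam just beyond $c$ therefore saves at least two crossings. Repeat. ∎

This costs no moves. Taking $S$ to be a disc with one seam gives a form of Levi's enlargement lemma: *a reduced tangle can be extended to a reduced tangle by a new strand with prescribed endpoints.*

A *hexagon system* is a seam system whose cells have three seam sides alternating with three boundary sides. It is a truncated ideal triangulation.

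**Lemma 4.** *Let $S$ have nonempty boundary and $\chi(S)<0$. For any graph $\gamma$ embedded in its interior, with $E$ edges and degrees at most four, there is a hexagon system in which each seam crosses $\gamma$ at most $2E+4$ times.*

*Proof.* Cap each boundary circle by a disc with a marked point. Take a triangulation containing a subdivision of $\gamma$, with the marked points inside distinct triangles. Take its dual cellulation, with the marked points among its vertices, and triangulate the dual cells by diagonals. Each dual cell meets $\gamma$ in a star with at most four legs, so every edge can be drawn to cross $\gamma$ at most four times.

Since $\gamma$ has at most $E+1$ faces, any two vertices are joined by an edge path crossing $\gamma$ at most $E$ times. Take a shortest-path forest rooted at the marked points, measuring length by crossings. Slide all vertices along the forest to their roots. The remaining edges become interior-disjoint arcs between marked points, each with at most $2E+4$ crossings.

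The faces are now discs with at most three sides. Repeatedly delete an edge of a monogon or bigon face. Because $\chi(S)<0$, this ends with an ideal triangulation. ∎

### 2.3 Closed braids

A *closed braid* is a wiring diagram whose left and right sides are glued to form an annulus. The following procedure is in the spirit of [8, 9].

Let there be $m$ wires. Perform rounds $j=m-1,\dots,1$. Before round $j$ the word is $vz$, where $v$ uses indices at most $j$, and $z$ has strictly increasing indices greater than $j$. If $v$ does not contain $s_j$, do nothing. Otherwise:

1. Rewrite $v$ as $v'\,s_js_{j-1}\cdots s_k$, where $v'$ uses indices less than $j$. The *staircase* $s_j\cdots s_k$ is empty if $k=j+1$.
2. Slide $s_{j-1}\cdots s_k$ past $z$ and around the annulus to the front of the word. This is an isotopy.

The final word is strictly increasing. Its components are therefore disjoint, and a component winding $d$ times has exactly $d-1$ crossings.

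**Lemma 5.** *If the word has $t$ letters, at most $t$ rounds do anything, and step 1 takes at most $t$ moves per round.*

*Proof.* Read $v$ from left to right, keeping the part already read in the required form. Let the next letter be $s_i$.

- If $i<k-1$, commute it past the staircase.
- If $i=k-1$, it extends the staircase.
- If $i=k$, apply a move to the bigon $s_ks_k$.
- If $i>k$, one $3\to3$ move turns $(s_j\cdots s_k)s_i$ into $s_{i-1}(s_j\cdots s_k)$.

Each letter costs at most one move, and no index absent from the original word ever appears. ∎

### 2.4 A certificate of tightness

Lifts are taken to the universal cover. A crossing is *lone* if the two lifted curves through a lift of it are distinct and meet nowhere else. The *multiplicity* $d(c)$ of a noncontractible curve $c$ is the largest $d$ such that $c$ is homotopic to a $d$th power.

A multicurve is *certified* if it has no contractible component, all crossings between different components are lone, and each component $c$ has at most $d(c)-1$ self-crossings that are not lone. The following criterion is standard (compare [9, 10]).

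**Lemma 6.** *A noncontractible curve $c$ has at least $d(c)-1$ self-crossings. A certified multicurve is tight.*

*Proof.* Call two lifts *parallel* if some nontrivial deck transformation preserves both. In the annular cover corresponding to its primitive root, $c$ lifts to a closed curve of winding number $d(c)$. Smoothing all crossings of this curve consistently with an orientation gives at least $d(c)$ circles, and each smoothing changes the number of components by one. So $c$ has at least $d(c)-1$ self-crossings between parallel, possibly equal, lifts.

Parallel lifts that meet do so infinitely often, so the lifts at a lone crossing are not parallel. In a flat or hyperbolic metric, non-parallel lifts stay near geodesics that diverge from each other at both ends. The parity of their intersection number is therefore invariant under homotopy.

Distinct lone crossings give distinct orbits of pairs of lifts. Thus every homotopic multicurve has at least as many crossings between non-parallel lifts as the given one has lone crossings. Adding the two lower bounds proves the lemma. ∎

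## 3. Surfaces with boundary

**Proposition 7.** *If $\Sigma$ has boundary, $O(n^2)$ moves turn any multicurve into a certified one.*

### 3.1 Tracks and loads

A *track* is a finite train track generically immersed in $\Sigma$. It consists of *branches*, which are arcs or closed curves, and trivalent *switches*, where two *small* branch ends merge tangentially into one *large* end. Branches may cross themselves and each other at transverse *double points*.

Thicken each branch to a thin band. The track *carries* $\gamma$ if $\gamma$ consists of the following pieces.

- Along each branch $e$, it is a wiring diagram with $w(e)\ge1$ wires. We call $w(e)$ the *width* of $e$.
- At each switch, the wires of the two small ends continue side by side into the large end.
- At each double point of branches $e,f$, it is a plain $w(e)\times w(f)$ grid.

A crossing in the wiring diagram of $e$ is *inner* and has *load* $w(e)$. A grid crossing between $e$ and $f$ has load $w(e)+w(f)$. Let $\Phi$ be the sum of all loads.

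A *route* is a bi-infinite smooth path in the lift of the track to the universal cover. Every lift of a component of $\gamma$ follows a route. We maintain this property:

> (★) Every route is injective, and the intersection of any two routes is empty or connected.

### 3.2 The initial track

Make $\gamma$ locally reduced. Its crossing-free components are now noncontractible. They never lie in a disc face of the other components, and they do not affect certification, so we may ignore them. Thus $\gamma$ is a graph with at most $2n$ edges.

If $\Sigma$ is an annulus, take one efficient seam. By Lemma 1(a), $\gamma$ is a closed braid, and Lemma 5 finishes the proof. So assume $\chi(\Sigma)<0$.

By Lemmas 4 and 3, there is an efficient hexagon system in which each seam has at most $W=4n+4$ crossings. Put the tangle in each hexagon in standard form with respect to its three seam sides. By Lemma 2 this costs at most $n^{3/2}$ moves in total.

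Take one branch across each seam, and three branches in each hexagon joining these in pairs. Delete unused branches and erase two-valent switches. The resulting embedded track carries $\gamma$, with the shuffles lying in the bands across the seams. All widths are at most $W$, so
$$\Phi\le nW=O(n^2).$$
Routes follow non-backtracking lines in the tree of lifted hexagons, so (★) holds.

### 3.3 Splitting a band

Suppose the track has a switch. Among the branches that have ends, choose $e$ of maximum width $w$. Both ends of $e$ are large, since a small end leads into a wider branch.

Draw $e$ horizontally. Let $L_0,L_1$ be the lower and upper branch ends at its left switch, and $R_0,R_1$ those at its right switch. Let $w_j$ be the width of $R_j$, so that $w=w_0+w_1$.

**Lemma 8.** *There is a sequence of moves and a change of track that replaces $e$ by at most four narrower branches and preserves (★). The number of $3\to3$ moves is at most the decrease in $\Phi$.*

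*Proof.* Slide the right switch leftwards along $e$. This shortens $e$ and lengthens $R_0$ and $R_1$, which run side by side. Colour a wire $j$ if it enters $R_j$. Immediately to the left of the moving switch we maintain a shuffle $H$, initially without crossings. Consider the next item to the left of $H$.

*Case 1: an inner crossing $x$ of differently coloured wires.* If these wires do not cross in $H$, add $x$ to $H$, which remains a shuffle.

Otherwise they bound a bigon. A third wire entering this bigon would have to cross both of them inside $H$. That is impossible, because it shares a colour with one of them. So the bigon is empty, and we apply $2\to0$ or $2\to1$. The result is again a shuffle.

*Case 2: an inner crossing $x$ of two wires of colour $j$.* These wires are consecutive within their colour, so they are adjacent at both ends of $H$. Any wire of $H$ crossing one of them crosses both. Such wires have colour $1-j$ and are mutually disjoint.

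Hence $x$ slides through $H$ using at most $w-w_j$ moves $3\to3$. Now slide the switch past $x$, so that $x$ lies in $R_j$. Its load drops by exactly $w-w_j$.

*Case 3: a grid with a transverse band of width $u$.* The shuffle has at most $w_0w_1$ crossings. Slide them through the grid one at a time, using at most $uw_0w_1$ moves $3\to3$. Then slide the switch through.

The grid becomes two grids, of sizes $w_0\times u$ and $w_1\times u$. Its total load drops by
$$uw_0(w-w_0)+uw_1(w-w_1)=2uw_0w_1.$$
This step is local, so it also applies when the transverse band is another part of $e$, $R_0$ or $R_1$.

*The end of the split.* Eventually $H$ is all that remains in $e$. Give a wire type $(i,j)$ if it runs from $L_i$ to $R_j$. Consider the following diagram. First, separate shuffles $H_0$ and $H_1$ sort the wires from $L_0$ and from $L_1$ by colour. The types are then ordered
$$(0,0),\ (0,1),\ (1,0),\ (1,1)$$
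from bottom to top. Next, the two middle groups cross in a grid.

This diagram is a shuffle with the same left colour sequence as $H$, so it is isotopic to $H$. Extend $L_i$ to contain $H_i$. Replace the rest of $e$ by one short branch for each type that occurs, with a double point between types $(0,1)$ and $(1,0)$ if both occur. Erase two-valent switches.

All new branches are narrower than $e$. Each crossing of $H$ had load $w$. It now lies in some $L_i$, or in a grid whose two widths sum to at most $w$. So no load increases, and this last step uses no moves.

*Property (★).* Collapsing the split back onto $e$ sends new routes to old routes. It does so injectively, because a passage through $e$ is determined by its type. Routes remain injective, and a transverse intersection of two routes remains a single point.

It remains to consider two routes that shared a lift of $e$.

- If their types there agree, they still run together there.
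- If their types differ in one coordinate, their common subpath ended at an end of $e$. It is merely shortened from that end.
- If their types differ in both coordinates, their whole intersection was this lift of $e$. It becomes empty or a single double point.

So (★) is preserved. ∎

Each split decreases the integer $\sum_e5^{w(e)}$. We therefore reach a track without switches. All splits together use at most $nW$ moves $3\to3$ and at most $n$ other moves.

### 3.4 The closed bands

Every band is now an immersed annulus, because $\Sigma$ is orientable. By (★), every component is noncontractible and every grid crossing is lone.

Consider a band with $m$ wires and $t$ inner crossings. Let $R$ be the total number of wires crossing it transversely. Then $mR\le2n$, since this product counts each grid crossing at most twice.

Gather the inner crossings in one stretch free of grids, using at most $tR$ moves. Then run the procedure of Section 2.3. In each round, step 1 costs at most $t$ moves. Step 2 sends fewer than $m$ crossings once around the band, and costs at most $mR$ moves. By Lemma 5 the total for this band is at most
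$$tR+t(t+mR)\le5nt.$$
Summing over the bands gives at most $5n^2$ moves.

The track has not changed, so the grid crossings are still lone. All inner crossings are now self-crossings. A component that runs $d$ times around its band has $d-1$ of them, and its multiplicity is at least $d$. So $\gamma$ is certified, which proves Proposition 7. ∎

By Lemma 6, Theorem A holds for surfaces with boundary.

## 4. Closed surfaces of genus at least two

### 4.1 A cutting curve

The next lemma also applies to the torus.

**Lemma 9.** *Let $\gamma$ be locally reduced on a closed surface $\Sigma$. Every nonseparating simple closed curve is homotopic to a simple curve $\sigma$, transverse to $\gamma$, with the following property. If $S$ is $\Sigma$ cut along $\sigma$, then every lift to $\widetilde S$ of an arc of $\gamma$ joins two different boundary lines.*

*Proof.* Among all generic closed curves in the homotopy class, choose $\sigma$ with the least number $k$ of crossings with $\gamma$ and, subject to this, with fewest self-crossings.

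On an orientable surface, a non-simple generic curve homotopic to a simple curve has an embedded monogon or bigon [10, Theorem 2.7]. Deleting the monogon, or exchanging the sides of the bigon and rounding its corners, would contradict our choice. So $\sigma$ is simple.

Suppose a lifted arc has both ends on a boundary line $\ell$. Let $\tau$ generate the stabilizer of $\ell$. For boundary points $x,y$ of $\widetilde S$, let $\operatorname{sep}(x,y)$ count the lifts of components of $\gamma\cap S$ that cross a path from $x$ to $y$ an odd number of times. This is independent of the path and satisfies the triangle inequality.

Take a seam system with a seam $\beta$ joining the two boundary circles of $S$. Lift $\beta$ to an arc from $x\in\ell$ to a point $y$. The segment of $\ell$ from $x$ to $\tau^Nx$ contains $Nk$ arc endpoints. At least $N-O(1)$ translates of our arc have both ends in it. Therefore
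$$\operatorname{sep}(\tau^Nx,y)\le N(k-2)+O(1),$$
where the error term is independent of $N$.

A power of the Dehn twist along the boundary circle covered by $\ell$ turns $\beta$ into a seam with a lift from $\tau^Nx$ to $y$. Make the twisted system efficient by Lemma 3. The resulting seam $\beta_N$ crosses $\gamma$ exactly $\operatorname{sep}(\tau^Nx,y)$ times. So the loop $\beta_N\beta^{-1}$ is homotopic to $\sigma^{\pm N}$ and has at most $N(k-2)+O(1)$ crossings with $\gamma$.

Lift this loop to the annular cover of $\Sigma$ corresponding to $\sigma$, and smooth its self-crossings consistently with an orientation. At least $N$ of the resulting circles are homotopic to the core. Each of these crosses the preimage of $\gamma$ at least $k$ times. Thus $Nk\le N(k-2)+O(1)$, which fails for large $N$. ∎

### 4.2 A transverse line field

**Lemma 10.** *Let $\Sigma$ be closed of genus at least two, and let one or two locally reduced multicurves be given, each with at most $n$ crossings. There is a nonempty finite set $P$ and a smooth line field $\xi$ on $\Sigma\setminus P$, of index $-\frac12$ at each point of $P$, such that each multicurve can be made transverse to $\xi$ by at most $n^{3/2}$ moves.*

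*Proof.* Homotopic essential simple closed curves are isotopic. So after isotoping the multicurves, we may assume that one curve $\sigma$ satisfies Lemma 9 for each of them. Cut along $\sigma$ to obtain $S$, and fix a hexagon system $\Xi$ on $S$.

Give $\partial S$ the boundary orientation. Name the sides of each hexagon $a_1,\beta_1,a_2,\beta_2,a_3,\beta_3$ in positive cyclic order, where $a_i\subset\partial S$.

We use a finite version of Thurston's spinning construction. Let $h_N$ be the product of boundary Dehn twists that slides both ends of every arc $N$ full turns backwards along $\partial S$. Let $\gamma$ be one of the multicurves. By Lemma 3, isotope $h_N(\gamma)$, fixing $\partial S$, so that $\Xi$ is efficient for it.

*Claim. For large $N$, every strand with an end on a side $a_i$ has its other end on $\beta_i$.*

Take a lifted arc of $\gamma$ starting on a boundary line $\ell$ and ending on $\ell'\neq\ell$. The lifted seams starting on $\ell$ form a bi-infinite sequence, and each separates $\widetilde S$. At most one of them ends on $\ell'$, and only finitely many meet a fixed path from $\ell$ to $\ell'$. Hence all of $\ell'$ lies on the forward side of every seam sufficiently far back in the sequence.

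After twisting, the arc starts arbitrarily far back on $\ell$ and still ends on $\ell'$. It must therefore cross the first seam ahead of its starting point. This seam is a side of its first hexagon. Since the arc does not backtrack in the tree of hexagons, it crosses that seam first. There are only finitely many arc ends in $S$, so the claim follows.

Fix an $N$ that works for each multicurve, and pull the picture back by $h_N^{-1}$. The claim now holds for the multicurves themselves, after isotopy, with respect to the single system $h_N^{-1}(\Xi)$. No moves have been used.

In each hexagon put $E_i=\beta_{i-1}\cup a_i$, with indices modulo 3. By the claim and efficiency, every strand joins two different intervals $E_i$.

Bend each seam near its ends to become tangent to $\sigma$, so that the corners $a_i\cap\beta_i$ become cusps and the corners $\beta_{i-1}\cap a_i$ become smooth. This is consistent because each seam end has one corner of each kind. Every hexagon becomes a triangle with three cusps and smooth sides $E_1,E_2,E_3$.

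Foliate each triangle with one three-pronged singularity, whose prongs run to the cusps, and with the leaves in each sector parallel to its side $E_i$. The tangent lines of these foliations fit together into a continuous line field on $\Sigma$, with one singularity of index $-\frac12$ per triangle.

The standard form of each tangle with respect to $E_1,E_2,E_3$ can be drawn transverse to the leaves. Indeed, its shuffles lie in collars of the sides, and each of its bands crosses one prong. Reaching these forms costs at most $n^{3/2}$ moves by Lemma 2. A close smooth approximation of the line field has the same indices and is still transverse. ∎

We use the Poincaré–Hopf formula with boundary in two forms. Suppose the boundary of a compact surface $B$ consists of curves and arcs transverse to a line field, and has $r$ corners. Rounding a corner creates at most one tangency, so
$$\Bigl|\,\sum_{p\in B}\operatorname{ind}(p)-\chi(B)\Bigr|\le\frac r2.\tag{1}$$
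If all corners are convex, the index sum equals $\chi(B)-q/2$. Here $q$ counts the corners at which the line of the field does not enter $B$.

**Lemma 11.** *Let $\gamma$ be transverse to a nonsingular smooth line field on a surface. Any sequence of moves on that surface can be carried out, up to isotopy, keeping $\gamma$ transverse. In particular, moves take a closed braid to a closed braid with the same number of wires, respecting their direction.*

*Proof.* A disc face has $q=2$, so it is not a monogon. Orient the line field near a bigon or triangle face. The two distinguished corners divide its boundary into a path where the leaves enter and a path where they exit. By the Poincaré–Bendixson theorem, every leaf in the face runs from one path to the other.

So the face has a neighbourhood in which the leaves are vertical and $\gamma$ is a wiring diagram. The move is $s_is_i\to1$, $s_is_i\to s_i$, or $s_is_{i+1}s_i\leftrightarrow s_{i+1}s_is_{i+1}$. Each preserves transversality. The result of a move is determined up to isotopy by the chosen face, so we can iterate. For closed braids, use the radial line field of the annulus. ∎

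### 4.3 Proof of Theorem A in genus at least two

Make $\gamma$ locally reduced and apply Lemma 10. Remove small discs around $P$ to obtain a surface $\Sigma^\circ$. Apply Proposition 7 on $\Sigma^\circ$. By Lemma 11 we may assume that the result, still called $\gamma$, is transverse to $\xi$. It is certified on $\Sigma^\circ$. We show that it is certified on $\Sigma$.

Lift $\gamma$ and $\xi$ to $\widetilde\Sigma$. All indices are negative, so (1) has two consequences.

- No disc is bounded by a simple loop in the lifted multicurve with at most one corner. Hence every lift is a simple line, and no component is contractible.
- A disc bounded by two arcs transverse to $\xi$ contains no singularity.

Let $x$ be lone on $\Sigma^\circ$, and let $\alpha,\alpha'$ be the lifts through a lift $\tilde x\in\widetilde\Sigma$. They are distinct, because lifts are simple. If they meet again, choose an intersection $y$ consecutive to $\tilde x$ along $\alpha$.

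The two subpaths from $\tilde x$ to $y$ bound a disc, which contains no singularity. This disc therefore lifts to the universal cover of $\Sigma^\circ$, contradicting that $x$ is lone there.

So lone crossings stay lone on $\Sigma$. Multiplicities can only increase when the discs are filled in. Hence $\gamma$ is certified on $\Sigma$, and it is tight by Lemma 6. ∎

## 5. The torus

Make $\gamma$ locally reduced. A *slope* is an isotopy class of essential simple closed curves.

**Structure.** For any slope, take $\sigma$ from Lemma 9. Now $S$ is an annulus, and every arc of $\gamma$ joins its two boundary circles. So a component meeting $\sigma$ always crosses it in the same direction.

With an efficient seam, Lemma 1(a) shows that the components missing $\sigma$ form a closed braid. Consequently no component is contractible, and the components homotopic to powers of $\sigma$ form a closed braid in an embedded annulus.

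Thus $\gamma$ is a union of *families* $\Gamma_1,\dots,\Gamma_r$ of distinct slopes, where $\Gamma_i$ is a closed braid with $m_i$ wires. Order them so that $m_1$ is largest, and orient the wires of each family coherently.

*For $i\ne j$, all crossings between $\Gamma_i$ and $\Gamma_j$ have the same sign.* To see this, cut along the curve $\sigma$ for the slope of $\Gamma_i$, and let $\rho$ be an arc of $\Gamma_j$. Choose an efficient seam homotopic, with fixed ends, to a copy of $\rho$ rotated slightly around the annulus.

No lift of $\rho$ separates the ends of a lifted seam, so the seam misses $\rho$. In the resulting rectangle, $\rho$ is a single strand, and it crosses each strand of $\Gamma_i$ exactly once. All arcs of $\Gamma_j$ traverse the annulus in the same direction, so the signs agree.

This structure persists under moves. The corners of a bigon have opposite signs, so no bigon involves two families. Hence each move either is a $3\to3$ move that changes every family only by an isotopy, or takes place within one family. In the second case Lemma 11 applies, because the disc faces of a family lie in its annulus.

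Call a family *finished* if it has exactly $\sum_c(d(c)-1)$ crossings of its own, summed over its components. This is the minimum by Lemma 6. A finished family therefore has no monogon or bigon face, and it stays finished. Components in different families cross minimally, by the sign property. It thus suffices to finish each family.

**The largest family.** Remove a small disc that misses $\gamma$ and the annulus of $\Gamma_1$. Apply Proposition 7 to $\gamma$ on the punctured torus. By Lemma 11, $\Gamma_1$ remains a closed braid in an annulus of this surface. Its own crossings are between parallel lifts, so none is lone. The multiplicity of each of its components is its winding number in the annulus, on either surface. Since $\gamma$ is certified, $\Gamma_1$ is finished. This costs $O(n^2)$ moves.

**The other families.** Put $M=\sum_i m_i$. Distinct slopes intersect, so
$$n\ \ge\ \sum_{i<j}m_im_j\ =\ \frac12\sum_i m_i(M-m_i)\ \ge\ \frac12(M-m_1)^2.$$
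Running the procedure of Section 2.3 on $\Gamma_2,\dots,\Gamma_r$ therefore takes at most $\sqrt{2n}$ rounds in total. Step 2 is an ambient isotopy, which carries the other families along.

To perform step 1 of round $j$ on $\Gamma_i$, take a disc $D$ meeting $\Gamma_i$ exactly in the diagram of $v$ on the lowest $j+1$ wires. Use Lemma 1(b) to make the whole tangle $\gamma\cap D$ reduced. Over all rounds this costs at most $n^2$ moves, since each application removes a crossing.

The strands of $\Gamma_i$ in $D$ still join the left side to the right side. Their permutation, like every permutation of $j+1$ elements, has a reduced word $v's_j\cdots s_k$ with $v'$ using indices less than $j$. Draw this word in $D$. Add the strands of the other families, with their prescribed endpoints, by the enlargement lemma of Section 2.2. Lemma 2 reaches this reduced tangle in at most $n^{3/2}$ moves.

These families cost at most $n^2+\sqrt{2n}\cdot n^{3/2}=O(n^2)$ moves altogether. This completes the proof of Theorem A. ∎

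## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Remove a small disc around each terminal. The medial graph of $G$ is a connected multicurve with $n$ crossings on the resulting surface. Its electrical moves are exactly the permitted transformations of $G$ [2, 3].

Apply Theorem A. Electrical moves preserve connectivity, so a deletable circle appears only if $G$ has lost all its edges, in which case we stop. Otherwise we reach a tight multicurve. Chang, Cossarini and Erickson [2, Section 3.2] proved that no sequence of electrical moves and their inverses takes a tight connected multicurve to one with fewer crossings. ∎

**Proof of Theorem C.** We bring both curves $\gamma,\gamma'$ to the same curve by $O(n^2)$ monotone homotopy moves, and then reverse one of the two sequences.

The proof of Theorem A always ends without contractible components. So if the curves are contractible, each becomes a simple contractible circle before it is deleted, and any two such circles are isotopic.

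Otherwise make both curves locally reduced. There are three cases.

*Annulus or torus.* After an isotopy, both curves are closed braids in the same annulus, with the same number $m$ of wires. Lemma 5 turns each into a strictly increasing word with one component. The only such word is $s_1s_2\cdots s_{m-1}$.

*Nonempty boundary and $\chi(\Sigma)<0$.* Choose a hexagon system for $\gamma$ by Lemma 4, viewing $\gamma$ as a one-edge graph if it is simple. Isotope both curves so that the system is efficient for them.

Each curve then follows the unique cyclically reduced closed walk in its homotopy class, in the graph dual to the seams. So in Section 3.2 both are carried by the same track, along the same closed path. In particular they give the same widths, which are $O(n)$.

The homotopy moves of Lemma 8 do not change the path followed by the curve. The track and path after a split therefore depend only on the previous track, the previous path and the chosen branch. Making the same choices for both curves leads to the same closed band. Gather the inner crossings in the same stretch of it. Section 3.4 then turns both words into $s_1\cdots s_{m-1}$.

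*Closed, of genus at least two.* Use Lemma 10 to make both curves transverse to one line field $\xi$, and in general position with each other. By the previous case, it suffices to show that they are homotopic in $\Sigma\setminus P$.

Choose lifts $\alpha,\alpha'$ to $\widetilde\Sigma$ that are both advanced one period by the same deck transformation $\tau$. By (1), they are simple lines.

If they are disjoint, they project to disjoint simple closed curves bounding an annulus in $\widetilde\Sigma/\langle\tau\rangle$. By (1) this annulus has index sum zero. It therefore contains no singularity, and it gives the required homotopy.

If they meet at $x$, they also meet at $\tau x$. Cut the segment of $\alpha$ from $x$ to $\tau x$ at its intersections with $\alpha'$. Each piece, together with a subpath of $\alpha'$, bounds a disc with two corners, which contains no singularity. So the segment is homotopic, with fixed ends and avoiding the singularities, to the segment of $\alpha'$ from $x$ to $\tau x$. Projecting to $\Sigma\setminus P$ completes the proof. ∎

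## References

1. S. Aranguri, H.-C. Chang, D. Fridman. Untangling planar graphs and curves by staying positive. *Proc. SODA*, 2022.
2. H.-C. Chang, M. Cossarini, J. Erickson. Lower bounds for electrical reduction on surfaces. *Proc. SoCG*, 2019. arXiv:1707.04683.
3. H.-C. Chang, J. Erickson. Electrical reduction, homotopy moves, and defect. arXiv:1510.00571, 2015.
4. H.-C. Chang, J. Erickson. Untangling planar curves. *Discrete Comput. Geom.* 58, 2017. arXiv:1702.00146.
5. H.-C. Chang, J. Erickson, D. Letscher, A. de Mesmay, S. Schleimer, E. Sedgwick, D. Thurston, S. Tillmann. Tightening curves on surfaces via local moves. *Proc. SODA*, 2018.
6. H.-C. Chang, A. de Mesmay. Tightening curves on surfaces monotonically with applications. *ACM Trans. Algorithms* 18(4), Article 36, 2022. arXiv:2003.00649.
7. L. Dubois. Making multicurves cross minimally on surfaces. *Proc. ESA*, 2024. arXiv:2402.04789.
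8. M. Geck, G. Pfeiffer. On the irreducible characters of Hecke algebras. *Adv. Math.* 102, 1993.
9. M. de Graaf, A. Schrijver. Making curves minimally crossing by Reidemeister moves. *J. Combin. Theory Ser. B* 70, 1997.
10. J. Hass, P. Scott. Intersections of curves on surfaces. *Israel J. Math.* 51, 1985.
11. J. Hass, P. Scott. Shortening curves on surfaces. *Topology* 33, 1994.
12. R. C. Penner, J. L. Harer. *Combinatorics of Train Tracks.* Princeton University Press, 1992.
13. E. Steinitz, H. Rademacher. *Vorlesungen über die Theorie der Polyeder.* Springer, 1934.
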